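\documentclass[11pt, reqno]{amsart}
\usepackage{fullpage}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notn}[thm]{Notation}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\QC}{QC}

\begin{document}

\title{The graded Bondal--Orlov conjecture for isolated singularities and for fourfolds}
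\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a graded form of the Bondal--Orlov conjecture for every flip and every flop of smooth varieties over an isolated quasi-homogeneous singularity, in every dimension. A flop induces an equivalence of $\Gm$-equivariant derived categories, and a flip induces a fully faithful functor with an explicit complement. No condition is placed on the exceptional locus. The same holds with $\Gm$ replaced by a specific finite cyclic subgroup. In dimension four we prove the statement for any two projective crepant resolutions of a quasi-homogeneous Gorenstein singularity, isolated or not. For anticanonical cones the cyclic group is trivial, and we obtain an ordinary derived equivalence.
\end{abstract}

\maketitle

Let $X_- \to Z \leftarrow X_+$ be a flip or a flop of smooth complex varieties. Bondal and Orlov conjectured that there is a fully faithful functor
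\begin{equation}\label{eqn:BO}
D^b(X_+) \hookrightarrow D^b(X_-)
\end{equation}
between bounded derived categories of coherent sheaves, which is an equivalence in the case of a flop \cite{BO95,BO02}; see also \cite{Ka02}. This is known for threefold flops \cite{Br}, for flops with one-dimensional fibers over hypersurface double points \cite{Ch,VdB,BoBo}, in the toric case \cite{Ka05}, and locally for symplectic resolutions \cite{Kal}. For flops of fourfolds it is open, and appears as Problem 36 of \cite{JS}.

The most flexible tool for constructing such functors is the window theorem of \cite{HL12,BFK}. One presents $X_\pm$ as two GIT quotients of the same space, and lifts both derived categories to the quotient stack. Every flip has such a presentation locally over $Z$, with group $\Gm$, but the space is usually very singular. Halpern-Leistner's derived $\Theta$-strata extend the window theorem to singular stacks \cite{HL15}. The resulting comparison of bounded derived categories, however, needs the stack to be quasi-smooth, with a condition on the weights of its obstruction spaces. Later results impose a symmetry on the weights \cite{HLS,HL20}. All of these hypotheses are restrictions on the geometry of the exceptional locus.

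In this note we assume instead that $Z$ is quasi-homogeneous, and we do not cross the wall between $X_-$ and $X_+$ at all. After adding an auxiliary vector space, each of $X_\pm$ can be connected by smooth elementary wall crossings to a stack which only remembers the complement of the vertex of $Z$. The wall crossings are indexed by the fixed components of the grading action. If the weight of the auxiliary space is chosen correctly, then all of them change the derived category in the same direction.

Our main result, Theorem \ref{thm:isolated}, applies to every flip over an isolated quasi-homogeneous singularity. It provides fully faithful functors
\begin{equation}\label{eqn:graded}
D^b(X_+/\Gm) \hookrightarrow D^b(X_-/\Gm) \qquad \text{and} \qquad D^b(X_+/\mu_N) \hookrightarrow D^b(X_-/\mu_N),
\end{equation}
where $N$ is any integer between two numbers $n(X_-) \leq n(X_+)$ attached to the grading. The complements are built from derived categories of fixed components. For a flop with $Z$ Gorenstein, $N$ is the degree of the volume form on $Z$ and both functors are equivalences. Theorem \ref{thm:fourfold} proves these equivalences for any two projective crepant resolutions of a quasi-homogeneous Gorenstein fourfold.

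Two consequences involve no group action in their conclusions. First, every flip or flop over an isolated quasi-homogeneous singularity is the transverse type of a flip or flop of smooth \emph{projective} varieties for which \eqref{eqn:BO} holds (Corollary \ref{cor:projective}). Second, all projective crepant resolutions of the anticanonical cone over a Gorenstein Fano threefold are derived equivalent (Corollary \ref{cor:anticanonical}).

\begin{rem}
We do not prove \eqref{eqn:BO} itself unless one can take $N=1$. The first functor in \eqref{eqn:graded} commutes with the shift of the grading by $N$. To forget the grading one would need a functor which commutes with the shift by $1$, and our construction does not provide this.
\end{rem}

\subsubsection*{Relation to earlier work}

The categorical input is the elementary wall crossing theorem of \cite{HL12,BFK}, together with the main equivalence of \cite{BoBo} in dimension four. Varying the quotient of $X \times \bA^k$ by $\Gm$ is a classical device. It is a form of Lerman's symplectic cut \cite{Le}, and is close to the constructions of Thaddeus \cite{Th} and W{\l}odarczyk \cite{Wl}. When $X = \bA^n$ and $k=1$, our structure theorem is the familiar equivalence between $\bA^n/\mu_n$ and the canonical bundle of $\bP^{n-1}$. Comparing varieties through auxiliary orbifold structures is a theme of \cite{Ka05}. What we add is the use of these constructions to compare two resolutions about whose exceptional loci nothing is known.

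\tableofcontents

\section{Definitions}

We work over $\bC$. For a group $G$ acting on $X$, the symbol $X/G$ always means the quotient stack, and $D^b$ is the bounded derived category of coherent sheaves. Functors are derived. The weight of an equivariant line bundle at a fixed point is the weight of the action on its fiber.

\begin{defn}
A \emph{cone} is a normal affine variety $Z = \Spec R$ with a grading $R = \bigoplus_{d \geq 0} R_d$ such that $R \neq R_0$. We let $\Gm$ act so that $g(t\cdot z) = t^d g(z)$ for $g \in R_d$. The \emph{vertex} is the fixed locus $Z^{\Gm} = \Spec R_0$, and its complement is denoted $Z^\circ$.
\end{defn}

The vertex is irreducible, and may have positive dimension. Every point of $Z$ has a limit as $t \to 0$, and only the points of the vertex have a limit as $t \to \infty$.

\begin{defn}
A \emph{graded resolution} of a cone $Z$ is a smooth connected $\Gm$-variety $X$ with an equivariant projective birational morphism $f : X \to Z$. Its \emph{core} is $C = f^{-1}(Z^{\Gm})$, and we write $X^\circ = X \setminus C$. A divisor on $X$ will be called \emph{nef} if it is nef relative to $f$.
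\end{defn}

\begin{rem}\label{rem:lift}
Every Weil divisor on a normal $\Gm$-variety $Y$ is linearly equivalent to an invariant one. A small projective birational morphism from a normal variety to $Y$ has the form $\Proj_Y \bigoplus_m \cO_Y(mD) \to Y$, so it is automatically equivariant. Thus both sides of any flip or flop of smooth varieties over a cone are graded resolutions.
\end{rem}

Let $F$ be a connected component of $X^{\Gm}$. We write $A(F)$ for the set of points whose limit as $t \to 0$ lies in $F$, and $B(F)$ for the set of points whose limit as $t \to \infty$ lies in $F$. By \cite{BB} these are smooth locally closed subvarieties, and are bundles of affine spaces over $F$. Their tangent spaces at $x \in F$ are the sums of the nonnegative and of the nonpositive weight spaces of $T_xX$, respectively. Because $f$ is proper, the sets $A(F)$ partition $X$ and the sets $B(F)$ partition $C$.

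\begin{defn}
Let $a(F)$ be the sum of the positive weights of $T_xX$ for $x \in F$, and let $-b(F)$ be the sum of the negative weights. We put
\[
n(F) = a(F) - b(F),
\]
which is the weight of $\omega_X^{-1}$ along $F$. Exactly one component has $A(F)$ open, or equivalently $b(F) = 0$. We call it the \emph{source}, and denote its value of $n(F)$ by $n(X)$.
\end{defn}

The action is nontrivial, so $n(X) \geq 1$.

\begin{ex}\label{ex:crepant}
Suppose that $Z$ is Gorenstein, and let $n(Z)$ be the weight of $\omega_Z^{-1}$ along the vertex. When $R_0 = \bC$ this means that $\omega_R \simeq R(-n(Z))$. If $X$ is a crepant graded resolution, then $\omega_X \simeq f^\ast \omega_Z$ equivariantly. Hence $n(F) = n(Z)$ for every fixed component $F$.
\end{ex}

\begin{notn}\label{notn:auxiliary}
An \emph{auxiliary space of weight $N$} is a pair $(V,\Gamma)$. Here $V$ is a nonzero representation of $\Gm$ whose weights are all negative and have sum $-N$. The group $\Gamma$ is either trivial or a second copy of $\Gm$, acting on $V$ by scalars and trivially on $X$. We set $T = \Gm \times \Gamma$ and define
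\[
X[V] = \big(X \times (V \setminus 0)\big)/T, \qquad \cY(X^\circ) = (X^\circ \times V)/T.
\]
Both stacks contain $\cU(X^\circ) = (X^\circ \times (V \setminus 0))/T$ as an open substack.
\end{notn}

\begin{ex}\label{ex:auxiliary}
We will use three choices.
\begin{enumerate}
\item If $V$ is a line and $\Gamma = \Gm$, then $X[V] = X/\Gm$. The stabilizer in $T$ of a nonzero vector is $\{(t,t^N)\}$, so the tautological character of $\Gamma$ becomes the character $t^N$.
\item If $V$ is a line and $\Gamma$ is trivial, then $X[V] = X/\mu_N$.
\item If $V = \bA^N$ with all weights $-1$ and $\Gamma$ is trivial, then $X[V]$ is a smooth variety. It is a Zariski locally trivial bundle over $\bP^{N-1}$ with fiber $X$.
\end{enumerate}
\end{ex}

\section{A structure theorem for graded resolutions}

The purpose of this section is to compare $X[V]$ with the stack $\cY(X^\circ)$, in which the core of $X$ does not appear.

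\begin{thm}\label{thm:structure}
Let $X$ be a graded resolution of a cone, and let $(V,\Gamma)$ be an auxiliary space of weight $N$.
\begin{enumerate}
\item If $K_X$ is nef and $N \leq n(X)$, then there is a fully faithful functor
\[ D^b(X[V]) \to D^b(\cY(X^\circ)). \]
The target has a semiorthogonal decomposition consisting of the image and of $n(F) - N$ copies of $D^b(F/\Gamma)$ for each fixed component $F$.
\item If $-K_X$ is nef and $N \geq n(X)$, then there is a fully faithful functor
\[ D^b(\cY(X^\circ)) \to D^b(X[V]). \]
The target has a semiorthogonal decomposition consisting of the image and of $N - n(F)$ copies of $D^b(F/\Gamma)$ for each fixed component $F$.
\end{enumerate}
These functors commute with restriction to $\cU(X^\circ)$, and with twisting by characters of $\Gamma$.
\end{thm}

We start by ordering the fixed components.

\begin{lem}\label{lem:order}
The fixed components can be numbered $F_1,\ldots,F_m$ so that the following hold, where $A_i = A(F_i)$ and $B_i = B(F_i)$.
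\begin{enumerate}
\item If $A_i \cap B_j$ contains a point which is not fixed, then $i<j$. In particular $A_i \cap B_j = \emptyset$ for $i>j$.
\item For every $j$, the sets $\bigcup_{i \geq j} A_i$ and $\bigcup_{i \leq j} B_i$ are closed in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
A power of an $f$-ample line bundle can be linearized, so there is an equivariant closed embedding $X \subset \bP(W) \times Z$ for some representation $W$. For a point $x = ([w],z)$, write $w = \sum w_r$ as a sum of weight vectors. Let $\nu_-(x)$ and $\nu_+(x)$ be the least and greatest $r$ with $w_r \neq 0$. On a fixed component $F$ these two functions are equal to a constant $\nu(F)$. We choose the numbering so that $\nu(F_1) \leq \cdots \leq \nu(F_m)$.

We have $\nu_- = \nu(F_i)$ on $A_i$ and $\nu_+ = \nu(F_j)$ on $B_j$. If $x \in A_i \cap B_j$, then $z$ is fixed. So if $x$ is not fixed we must have $\nu_-(x) < \nu_+(x)$, which proves (1).

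For (2), let $r = \nu(F_j)$. The set $\{\nu_- \geq r\}$ is closed in $X$, and $\{\nu_- = r\}$ is open in it. On this open subset the limit as $t \to 0$ is the morphism $([w],z) \mapsto ([w_r], \lim_{t \to 0} t \cdot z)$. Therefore each $A_i$ with $\nu(F_i) = r$ is open in $\{\nu_- \geq r\}$. The set $\bigcup_{i \geq j} A_i$ is obtained from $\{\nu_- \geq r\}$ by removing some of these $A_i$, so it is closed. The same argument, applied to the closed set $C \cap \{\nu_+ \leq r\}$ and the limit as $t \to \infty$, shows that $\bigcup_{i \leq j} B_i$ is closed.
\end{proof}

The next observation is what makes all of the wall crossings go in the same direction.

\begin{lem}\label{lem:monotone}
If $K_X$ is nef, then $n(F) \geq n(X)$ for every fixed component $F$. If $-K_X$ is nef, then $n(F) \leq n(X)$ for every $F$.
\end{lem}

\begin{proof}
We use induction on the index $j$ of $F = F_j$. There is nothing to prove for the source. Otherwise $b(F_j) > 0$, so $B_j$ contains a point $x$ which is not fixed. By Lemma \ref{lem:order} it lies in $A_i$ for some $i<j$. The orbit map of $x$ extends to an equivariant morphism $\gamma : \bP^1 \to X$ with $\gamma(0) \in F_i$ and $\gamma(\infty) \in F_j$. Its image lies in a fiber of $f$, because $f(x)$ is fixed.

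The degree of an equivariant line bundle on $\bP^1$ is its weight at $0$ minus its weight at $\infty$. Hence
\[
\deg \gamma^\ast \omega_X = n(F_j) - n(F_i).
\]
The left side is nonnegative if $K_X$ is nef and nonpositive if $-K_X$ is nef, which completes the induction.
\end{proof}

We will use the window theorem in the following form. It is the case of a torus in \cite[Theorem 3.5.2]{BFK}; see also \cite[Theorem 2.10 and Proposition 4.5]{HL12}.

\begin{prop}\label{prop:elementary}
Let $T = \Gm \times \Gamma$ be a torus acting on a smooth quasi-projective variety $Q$. Let $F$ be a connected component of $Q^{\Gm}$, and let $S^+$ and $S^-$ be the sets of points with a limit in $F$ as $t \to 0$ and as $t \to \infty$, respectively. Assume that both are closed in $Q$. Let $\eta^+$ and $-\eta^-$ be the sums of the positive and of the negative $\Gm$-weights of $TQ|_F$. For $\eta \geq 0$, let $\cG_\eta \subset D^b(Q/T)$ be the full subcategory of complexes whose restriction to $F$ has $\Gm$-weights in $[0,\eta)$.
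\begin{enumerate}
\item Restriction gives equivalences
\[
\cG_{\eta^-} \simeq D^b\big((Q \setminus S^+)/T\big), \qquad \cG_{\eta^+} \simeq D^b\big((Q \setminus S^-)/T\big).
\]
\item The larger of the categories $\cG_{\eta^\pm}$ has a semiorthogonal decomposition consisting of the smaller one and of $|\eta^+ - \eta^-|$ copies of $D^b(F/\Gamma)$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:structure}]
Let $P = X \times V$. All weights of $V$ are negative, so the components of $P^{\Gm}$ are the $F_j \times 0$. The points which flow to $F_j \times 0$ as $t \to 0$ and as $t \to \infty$ form the sets
\[
S_j^+ = A_j \times 0 \qquad \text{and} \qquad S_j^- = B_j \times V.
\]
Define $T$-invariant subsets
\begin{align*}
P_j &= P \setminus \Big( \bigcup_{i \leq j} S_i^- \cup \bigcup_{i > j} S_i^+ \Big) \qquad (0 \leq j \leq m), \\
Q_j &= P \setminus \Big( \bigcup_{i < j} S_i^- \cup \bigcup_{i > j} S_i^+ \Big) \qquad (1 \leq j \leq m).
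\end{align*}
They are open by part (2) of Lemma \ref{lem:order}. The $A_i$ cover $X$ and the $B_i$ cover $C$, so
\[
P_0/T = X[V] \qquad \text{and} \qquad P_m/T = \cY(X^\circ).
\]

Part (1) of Lemma \ref{lem:order} shows that $S_j^+$ and $S_j^-$ are contained in $Q_j$. They are the intersections of $Q_j$ with the closed sets $\bigcup_{i \geq j} S_i^+$ and $\bigcup_{i \leq j} S_i^-$, so they are closed in $Q_j$. Moreover
\[
Q_j \setminus S_j^+ = P_{j-1} \qquad \text{and} \qquad Q_j \setminus S_j^- = P_j.
\]
Thus Proposition \ref{prop:elementary} applies to $Q_j$, with $\eta^+ = a(F_j)$ and $\eta^- = b(F_j) + N$. The difference of the window sizes is
\[
\eta^+ - \eta^- = n(F_j) - N.
\]

In case (1) this is nonnegative for every $j$, by Lemma \ref{lem:monotone}. The inclusion $\cG_{\eta^-} \subset \cG_{\eta^+}$ then gives a fully faithful functor $D^b(P_{j-1}/T) \to D^b(P_j/T)$, whose complement consists of $n(F_j) - N$ copies of $D^b(F_j/\Gamma)$. We compose these functors for $j = 1,\ldots,m$. In case (2) every difference is nonpositive, so we have functors $D^b(P_j/T) \to D^b(P_{j-1}/T)$, and we compose them in the opposite order.

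Each step extends a complex to $Q_j$ and then restricts it. The set $X^\circ \times (V \setminus 0)$ is contained in every $P_j$, so each step commutes with restriction to $\cU(X^\circ)$. Each step also commutes with characters of $\Gamma$, because they preserve the categories $\cG_\eta$.
\end{proof}

\section{The case of isolated singularities}

We now compare two resolutions which agree away from the vertex. By Remark \ref{rem:lift}, the following includes every flip and flop of smooth varieties over a cone which is smooth away from its vertex. Indeed, a small projective birational morphism is an isomorphism over the smooth locus.

\begin{thm}\label{thm:isolated}
Let $X_+$ and $X_-$ be graded resolutions of a cone $Z$, and assume that the birational map between them restricts to an isomorphism $X_+^\circ \simeq X_-^\circ$. Assume that $K_{X_+}$ and $-K_{X_-}$ are nef. Then $n(X_-) \leq n(X_+)$. For every auxiliary space $(V,\Gamma)$ whose weight satisfies
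\[
n(X_-) \leq N \leq n(X_+),
\]
there is a fully faithful functor
\[
\Phi : D^b(X_+[V]) \to D^b(X_-[V])
\]
which commutes with restriction to $\cU(X_\pm^\circ)$ and with characters of $\Gamma$. The target has a semiorthogonal decomposition consisting of the image of $\Phi$ and of $|n(F) - N|$ copies of $D^b(F/\Gamma)$ for each fixed component $F$ of $X_+$ and each fixed component $F$ of $X_-$.

In particular, there are fully faithful functors
\[
D^b(X_+/\Gm) \to D^b(X_-/\Gm) \qquad \text{and} \qquad D^b(X_+/\mu_N) \to D^b(X_-/\mu_N).
\]
If $K_{X_+}$ and $K_{X_-}$ are both numerically trivial over $Z$, then $n(X_+) = n(X_-)$ and all of these functors are equivalences.
\end{thm}

\begin{ex}
For the standard flip, $X_-$ is the total space of $\cO(-1)^{\oplus q}$ on $\bP^{p-1}$ and $X_+$ is the total space of $\cO(-1)^{\oplus p}$ on $\bP^{q-1}$, where $p \geq q \geq 2$. If $\Gm$ scales the fibers, then $n(X_-) = q$ and $n(X_+) = p$. The complement of $D^b(X_+/\mu_N)$ has $(p-N)q + (N-q)p = N(p-q)$ exceptional objects, as one expects from \cite{BO95}.
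\end{ex}

The remaining point is that the range of allowed weights is not empty.

\begin{lem}\label{lem:inequality}
If $X_\pm$ are graded resolutions of a cone $Z$ with $K_{X_+}$ and $-K_{X_-}$ nef, then $n(X_-) \leq n(X_+)$.
\end{lem}

\begin{proof}
Let $W$ be the normalization of the graph of the birational map, with projections $p_\pm : W \to X_\pm$. The identification of rational top forms defines an invariant rational section $s$ of
\[
L = p_-^\ast \omega_{X_-} \otimes p_+^\ast \omega_{X_+}^{-1}.
\]
Its divisor $D$ has zero pushforward to $Z$, and $-D$ is nef over $Z$. By the negativity lemma \cite[Lemma 3.39]{KM}, $D$ is effective, so $s$ is regular.

Choose $w \in W$ such that $s(w) \neq 0$ and $p_\pm(w)$ flow to the sources of $X_\pm$ as $t \to 0$. These conditions hold on a dense open set. Because $W$ is proper over $Z$, the orbit map of $w$ extends to an equivariant morphism $\gamma : \bA^1 \to W$. The line bundle $\gamma^\ast L$ has weight $e = n(X_+) - n(X_-)$ at the origin. A nonzero invariant rational section of such a bundle vanishes to order exactly $e$ at the origin. Since $\gamma^\ast s$ is regular, $e \geq 0$.
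\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:isolated}]
The inequality is Lemma \ref{lem:inequality}. The equivariant isomorphism $X_+^\circ \simeq X_-^\circ$ identifies $\cY(X_+^\circ)$ with $\cY(X_-^\circ)$. We apply part (1) of Theorem \ref{thm:structure} to $X_+$ and part (2) to $X_-$, and define $\Phi$ as the composition
\[
D^b(X_+[V]) \hookrightarrow D^b(\cY(X_+^\circ)) \simeq D^b(\cY(X_-^\circ)) \hookrightarrow D^b(X_-[V]).
\]
The compatibilities and the semiorthogonal decomposition follow from those in Theorem \ref{thm:structure}. The statements for $\Gm$ and $\mu_N$ are cases (1) and (2) of Example \ref{ex:auxiliary}.

If both canonical classes are numerically trivial, then Lemma \ref{lem:inequality} applies in both directions, so $N = n(X_+) = n(X_-)$. Both parts of Lemma \ref{lem:monotone} apply as well, so $n(F) = N$ for every $F$. The complement of the image of $\Phi$ is therefore zero.
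\end{proof}

The third choice in Example \ref{ex:auxiliary} leads to a statement about ordinary derived categories of projective varieties.

\begin{cor}\label{cor:projective}
In Theorem \ref{thm:isolated}, assume that the vertex of $Z$ is a point and that $X_\pm \to Z$ are isomorphisms over $Z^\circ$. Let $n(X_-) \leq N \leq n(X_+)$. Then there are birational morphisms of projective varieties
\[
Y_- \to Y_0 \leftarrow Y_+,
\]
with $Y_\pm$ smooth, which have the following properties.
\begin{enumerate}
\item They are isomorphisms outside a subvariety $\bP^{N-1} \subset Y_0$. Zariski locally along this subvariety, the diagram is the product of $X_- \to Z \leftarrow X_+$ with $\bA^{N-1}$.
\item There is a fully faithful functor $D^b(Y_+) \to D^b(Y_-)$. It is an equivalence if $K_{X_\pm}$ are numerically trivial over $Z$.
\end{enumerate}
\end{cor}

\begin{proof}
Start from the equivariant compactification $\Proj R[u]$ of $Z$, where $u$ has degree $1$, and resolve its singularities equivariantly away from the vertex. Since $Z^\circ$ is smooth, this gives a projective $\Gm$-variety $\bar Z$ which contains $Z$ and is smooth outside the vertex. Glue $X_\pm$ to $\bar Z \setminus Z^{\Gm}$ along $Z^\circ$ to obtain smooth varieties $\bar X_\pm \to \bar Z$. The closure of a relatively ample divisor on $X_\pm$ is ample over $\bar Z$, so $\bar X_\pm$ are projective.

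Take $V = \bA^N$ with all weights $-1$ and $\Gamma$ trivial, and put
\[
Y_\pm = \big(\bar X_\pm \times (V \setminus 0)\big)/\Gm, \qquad Y_0 = \big(\bar Z \times (V \setminus 0)\big)/\Gm.
\]
These are projective fiber bundles over $\bP^{N-1}$, trivial over the standard affine charts. This proves (1).

For (2), let $O = (\bar Z \setminus Z^{\Gm}) \times (V \setminus 0)$, regarded as an open subset of $\bar X_\pm \times V$. We repeat the proof of Theorem \ref{thm:structure} with $P_j \cup O$ and $Q_j \cup O$ in place of $P_j$ and $Q_j$. The sets $S_j^\pm$ are closed in $Q_j$ and disjoint from $O$, so they are closed in $Q_j \cup O$. Proposition \ref{prop:elementary} therefore applies with the same window sizes. The first quotient in the sequence is $Y_\pm$. The last is $((Z^\circ \times V) \cup O)/\Gm$, which is the same for both signs. We conclude as in the proof of Theorem \ref{thm:isolated}.
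\end{proof}

\begin{rem}
The same detour is available for some non-abelian variations of GIT whose two sides are orbifolds. Let $3 \leq r < m$, and let $\Gm$ act nontrivially on $\bC^m$ with weights of sum zero. The representation $\Hom(\bC^r,\bC^m)$ of $\mathrm{SL}_r \times \Gm$ has trivial determinant, but it is not quasi-symmetric, so \cite{HLS} does not apply to its two GIT quotients $\mathcal{X}_\pm$. These are quotients by $\Gm$ of open subsets of the Pl\"ucker cone, on which $\mu_m$ acts by scalars. The stacks $\mathcal{X}_\pm/\mu_m$ are the two extreme GIT quotients by $\Gm$ of the canonical bundle of $\mathrm{Gr}(r,m)$, which is smooth and equivariantly Calabi--Yau. They are therefore derived equivalent, by the theorem on torus quotients in \cite{HL12}.
\end{rem}

\section{Extension to fourfolds with non-isolated singularities}

When $X_+^\circ$ and $X_-^\circ$ differ, Theorem \ref{thm:structure} reduces the problem to a comparison of these two open sets. The action on them has finite stabilizers, so this is a problem in one dimension less. For fourfolds it is solved by the theory of threefold flops.

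\begin{thm}\label{thm:fourfold}
Let $Z$ be a Gorenstein cone of dimension four, and let $X_+$ and $X_-$ be projective crepant resolutions of $Z$. Then the action of $\Gm$ lifts to both. For every auxiliary space of weight $N = n(Z)$ there is an equivalence $D^b(X_+[V]) \simeq D^b(X_-[V])$. In particular,
\[
D^b(X_+/\Gm) \simeq D^b(X_-/\Gm) \qquad \text{and} \qquad D^b(X_+/\mu_N) \simeq D^b(X_-/\mu_N).
\]
\end{thm}

\begin{cor}\label{cor:anticanonical}
Let $Z$ be a Gorenstein cone of dimension four with $n(Z) = 1$. Then all projective crepant resolutions of $Z$ are derived equivalent. This applies to
\[
Z = \Spec \bigoplus_{d \geq 0} H^0(M, \omega_M^{-d})
\]
for every Fano threefold $M$ with canonical Gorenstein singularities.
\end{cor}

\begin{proof}
Take $N=1$ in Theorem \ref{thm:fourfold}. The anticanonical ring $R$ of $M$ is Cohen--Macaulay by Kawamata--Viehweg vanishing and Serre duality. Its canonical module is $\bigoplus_d H^0(M,\omega_M^{1-d}) = R(-1)$.
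\end{proof}

We will use the following theorem of Bodzenta and Bondal \cite{BoBo}, which builds on \cite{Br,Ch,VdB}.

\begin{prop}\label{prop:curves}
Let $U \to Y \leftarrow U'$ be a flop of smooth quasi-projective varieties in which all fibers have dimension at most one. Assume that $Y$ has at worst canonical hypersurface singularities of multiplicity two. If $p$ and $q$ are the projections from $U \times_Y U'$ to $U$ and $U'$, then $q_\ast p^\ast : D^b(U) \to D^b(U')$ is an equivalence.
\end{prop}

\begin{lem}\label{lem:chain}
In the situation of Theorem \ref{thm:fourfold}, the action lifts to $X_\pm$. Moreover, $X_+^\circ$ and $X_-^\circ$ are connected by a finite sequence of equivariant flops satisfying the hypotheses of Proposition \ref{prop:curves}.
\end{lem}

\begin{proof}
Every step of a minimal model program over $Z$ which starts from an equivariant model is equivariant. For contractions this holds because $\Gm$ is connected, and for flips it holds by Remark \ref{rem:lift}. The singularities of $Z$ are canonical. Running the program on an equivariant resolution therefore produces an equivariant projective crepant model which is $\mathbb{Q}$-factorial and terminal \cite{BCHM}.

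Let $X_0$ be any such model, and let $X'$ be a projective crepant resolution of $Z$. Both are minimal models over $Z$, so they are isomorphic in codimension one. Let $D$ be the strict transform on $X_0$ of an effective relatively very ample divisor on $X'$. For small $\epsilon > 0$, the $(K_{X_0} + \epsilon D)$-minimal model program over $Z$ with scaling terminates \cite[Corollary 1.4.2]{BCHM}. The linear system of $D$ has no fixed divisor, so every step is small. Since the canonical class is pulled back from $Z$, every step is a flop
\[
X_i \to Y_i \leftarrow X_{i+1}.
\]
On the last model the transform of $D$ is semiample over $Z$, and it defines a small birational morphism to $X'$. This is an isomorphism because $X'$ is $\mathbb{Q}$-factorial. Hence the action lifts to $X'$. We may now take $X_0 = X_+$ and $X' = X_-$.

The intermediate models may be singular. We show by induction that the preimages $X_i^\circ$ of $Z^\circ$ are smooth. The set $Z^\circ$ is covered by the open sets $Z_g = \{g \neq 0\}$ for homogeneous $g$ of positive degree. If $S = \{g = 1\}$, then the action map $\Gm \times S \to Z_g$ is \'etale and surjective. The pullback of the $i$-th flop along this map is the product of $\Gm$ with the diagram of threefolds
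\[
X_{i,S} \to Y_{i,S} \leftarrow X_{i+1,S},
\]
where the subscript denotes the preimage of $S$. On each connected component this diagram is a flop or an isomorphism.

If $X_i^\circ$ is smooth, then so is $X_{i,S}$. Thus $Y_{i,S}$ is Gorenstein and terminal, so its singularities are isolated compound Du Val points \cite[Corollary 5.38]{KM}. These are canonical hypersurface singularities of multiplicity two. The flop of a smooth threefold is smooth \cite[Theorem 6.15]{KM}, so $X_{i+1,S}$ is smooth. Finally, a small contraction of a threefold has fibers of dimension at most one. All of these properties pass to the product with $\Gm$ and are \'etale local, which proves the lemma.
\end{proof}

\begin{lem}\label{lem:base_change}
Let $U \to Y \leftarrow U'$ be a $\Gm$-equivariant flop as in Proposition \ref{prop:curves}. For every auxiliary space there is an equivalence
\[
D^b\big((U \times V)/T\big) \simeq D^b\big((U' \times V)/T\big).
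\]
\end{lem}

\begin{proof}
Let $\Psi_0 = q_\ast p^\ast$, and let $\Psi$ be the functor defined by the correspondence $((U \times_Y U') \times V)/T$. It preserves bounded coherent complexes because the source is smooth and $q$ is proper. Let $\pi$ denote the projection from $U \times V$ to $U$, and likewise for $U'$. Flat base change gives $\Psi \pi^\ast \simeq \pi^\ast \Psi_0$ on $T$-equivariant complexes.

The stacks in question are smooth quotients of quasi-projective varieties by a torus. So their unbounded derived categories $\QC$ are compactly generated, and the compact objects form $D^b$. The category $D^b((U \times V)/T)$ is generated under cones and summands by the objects $\pi^\ast E$, where $E$ runs over twists by characters of $T$ of powers of an equivariant ample line bundle on $U$. For two such objects,
\[
\RHom(\pi^\ast E, \pi^\ast E') = \big(\RHom_U(E,E') \otimes \bC[V]\big)^T.
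\]
The same formula holds on $U'$ for $\Psi_0 E$ and $\Psi_0 E'$, and the map induced by $\Psi$ is the one induced by $\Psi_0$. It is an isomorphism by Proposition \ref{prop:curves}. Hence $\Psi$ is fully faithful.

Suppose that $G \in \QC((U' \times V)/T)$ is right orthogonal to every $\Psi(\pi^\ast E)$. Summing over the characters of $T$ shows that the non-equivariant complex $\RHom_{U'}(\Psi_0 E, \pi_\ast G)$ vanishes for every $E$. The objects $\Psi_0 E$ generate $D^b(U')$, so $\pi_\ast G = 0$. Since $\pi$ is affine, $G = 0$. The image of $\Psi$ therefore contains a set of compact generators. It is closed under summands, because the source is idempotent complete, so $\Psi$ is essentially surjective.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fourfold}]
By Lemma \ref{lem:chain} both $X_\pm$ are graded resolutions, and by Example \ref{ex:crepant} we have $n(F) = N$ for all of their fixed components. Theorem \ref{thm:structure} thus gives equivalences $D^b(X_\pm[V]) \simeq D^b(\cY(X_\pm^\circ))$. Applying Lemma \ref{lem:base_change} to each flop in Lemma \ref{lem:chain} gives the middle equivalence in
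\[
D^b(X_+[V]) \simeq D^b(\cY(X_+^\circ)) \simeq D^b(\cY(X_-^\circ)) \simeq D^b(X_-[V]). \qedhere
\]
\end{proof}

\end{document}
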